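\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Lin}{Lin}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Failure of $a$-contraction and non-uniqueness of intermediate shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The method of $a$-contraction with shifts proves that a shock is unique among weak solutions, provided a suitable weight exists. For intermediate families such a weight may not exist. We show that this is a property of the equations and not a defect of the method. For generic genuinely nonlinear systems, outside a semidefinite borderline case, a Lax shock is unique among entropy solutions with nearby traces on the shock if and only if it satisfies a local $a$-contraction. For small shocks, the matrix condition found by Faile is therefore the threshold for uniqueness. Under a further open condition our solutions are continuous except for finitely many Lax shocks, and so have strong traces on all curves. This covers arbitrarily weak slow shocks of planar isentropic magnetohydrodynamics. For those shocks we also show that a second entropy restores uniqueness.
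\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\mathcal V\subset\R^n$ be open and convex, let $f:\mathcal V\to\R^n$ be smooth, and consider
\begin{equation}\label{eq:cl}
u_t+f(u)_x=0,\qquad \eta(u)_t+q(u)_x\le0,\qquad t>0,\ x\in\R .
\end{equation}
Here $(\eta,q)$ is a smooth entropy pair with $\eta''>0$. An \emph{entropy solution} is a distributional solution of \eqref{eq:cl}, initial data included, with values in a compact subset of $\mathcal V$. The system is assumed strictly hyperbolic, with all fields genuinely nonlinear. We write $A=f'$, with eigenvalues $\lambda_1<\dots<\lambda_n$ and eigenvectors normalized by $\eta''(r_j,r_k)=\delta_{jk}$, $l_j=r_j^t\eta''$.

Fix a Lax shock $(u_L,u_R,\sigma)$ of a family $1<i<n$. We assume that it dissipates entropy strictly and satisfies Majda's condition:
\begin{equation}\label{eq:majda}
\{r_k(u_L)\}_{k<i},\quad u_R-u_L,\quad\{r_k(u_R)\}_{k>i}\quad\text{form a basis of }\R^n .
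\end{equation}
Both assumptions hold for small shocks. Let $\mathcal S^\epsilon$ be the class of entropy solutions for which there is a Lipschitz curve $h$, with $h(0)=0$, carrying strong traces $u_\pm$ such that
\[
|u_-(t)-u_L|+|u_+(t)-u_R|\le\epsilon\quad\text{for a.e. }t .
\]
Strong traces means that $\sup_{0<y<r}|u(t,h(t)\pm y)-u_\pm(t)|\to0$ in $L^1_{loc}(dt)$ as $r\to0$. The subclass $\mathcal S^\epsilon_{weak}$ used in \cite{Fai} consists of those solutions having strong traces on every Lipschitz curve.

The $a$-contraction method \cite{LV,KV} looks for a weight $a>0$ making
\begin{equation}\label{eq:E}
E(t)=a\int_{-\infty}^{h(t)}\eta(u|u_L)\,dx+\int_{h(t)}^\infty\eta(u|u_R)\,dx
\end{equation}
non-increasing, where $\eta(u|v)=\eta(u)-\eta(v)-\eta'(v)(u-v)$. It works for extremal shocks, and leads to the weak-BV uniqueness theorem for $2\times2$ systems \cite{GKV,CKV}. For intermediate families, Serre and Vasseur treated the contact discontinuity of gas dynamics \cite{SV1} and rich systems \cite{SV2}, while Kang and Vasseur showed that the method fails in magnetohydrodynamics (MHD) \cite{KV}. Faile \cite{Fai} then identified what decides the matter for small shocks. Orient $r_i$ by $\nabla\lambda_i\cdot r_i>0$ and define at $u_L$
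\begin{equation}\label{eq:faile}
Q_C(v)=l_if''(v,v)-C\,\eta''\big((A-\lambda_i)v,v\big),\qquad v\in V=\operatorname{span}\{r_k\}_{k\ne i}.
\end{equation}
He proved that $E$ decreases on $\mathcal S^\epsilon_{weak}$ with $a=1+Cs$, where $s$ is the shock strength, if $Q_C$ is negative definite. He also proved that semidefiniteness is necessary for this, and that it fails for MHD at suitable states.

These negative results concern the functional \eqref{eq:E}. They leave open whether the shocks are unique and stable for some other reason. One might expect so, since small shocks are always unique among entropy solutions of small variation \cite{BG}. We show that in general they are not.

To state the result for shocks of any strength, let the subscripts $-,+$ denote evaluation at $u_L,u_R$, and set
\begin{gather*}
\mathcal T=\{(v_-,v_+,\varsigma):(A_+-\sigma)v_+-(A_--\sigma)v_-=\varsigma(u_R-u_L)\},\\
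J_\pm=\tfrac12\eta''_\pm\big((A_\pm-\sigma)v_\pm,v_\pm\big).
\end{gather*}
Thus $\mathcal T$ is the space of linearized Rankine--Hugoniot perturbations, and $J_\pm$ are their fluxes of relative entropy. The dissipation of \eqref{eq:E} is $J_+-aJ_-$ to leading order.

We need two conditions on the flux. Let $\cR=\R^n$, except for \emph{wave systems}
\[
u=(\mathbf v,\mathbf u),\qquad f=(-\mathbf u,-W'(\mathbf v)),
\]
where we take $\cR=\{0\}\times\R^{n/2}$. In both settings $f''$ takes values in $\cR$. Put $\mathcal E=\cR\times\R^2$, $\lambda=(\lambda_k)_k$ and $\one=(1,\dots,1)$, and let $\one_j$ be the $j$th coordinate vector. At each state define
\begin{gather*}
Me=\sum_ke_kf''(r_k,r_k),\qquad m_j=l_jM=(m_{jk})_k,\qquad \cL e=(Me,\one\cdot e,\lambda\cdot e)\in\mathcal E,\\
B_j=\{y\in\R^n:(\lambda-\lambda_j\one)\cdot y=0\},\qquad Z_j=\{y\in B_j:m_j\cdot y=0\},\\
\cN_jy=-\Big(\sum_{k\ne j}\frac{m_k\cdot y}{\lambda_j-\lambda_k}f''(r_j,r_k),\ 0,\ m_j\cdot y\Big)-(r_j\cdot\nabla\cL)\,y\in\mathcal E .
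\end{gather*}
Genuine nonlinearity says $m_{jj}\ne0$, so $m_j$ and $\lambda-\lambda_j\one$ are independent.
\begin{description}
\item[(N)] The range of $\cL$ and the spaces $\cN_j(B_j)$ together span $\mathcal E$.
\item[(C)] There is $e^*$ with positive entries and $(\lambda-\sigma\one)\cdot e^*=0$ such that
\begin{equation}\label{eq:cone}
\nu\ne0,\ \nu\cdot e^*\ge0\quad\Longrightarrow\quad\nu_j>0\text{ and }\nu\not\perp Z_j\text{ for some }j .
\end{equation}
\end{description}
Both conditions are open. In Section \ref{sec:ex} we show that (N) is generic, and that (C) holds when genuine nonlinearity is weak compared with the coupling between the families.

\begin{theorem}\label{thm:main}
Take the shock $(u_L,u_R)$ as initial data.
\begin{enumerate}
\item[(i)] If $J_+-aJ_-$ is negative definite on $\mathcal T$ for some $a>0$, then for small $\epsilon$ the shock is the only solution in $\mathcal S^\epsilon$.
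\item[(ii)] Suppose there is no $a>0$ for which $J_+-aJ_-$ is negative semidefinite on $\mathcal T$, and that \textup{(N)} holds at $u_L$ and $u_R$. Then for every $\epsilon>0$ there are infinitely many solutions in $\mathcal S^\epsilon$. They stay within $\epsilon$ of $u_L$ to the left of $h$, and of $u_R$ to its right.
\item[(iii)] If moreover \textup{(C)} holds at $u_L$ and $u_R$, these solutions can be taken continuous for $t>0$ except for at most $n$ Lax shocks. In particular they belong to $\mathcal S^\epsilon_{weak}$.
\end{enumerate}
\end{theorem}

Part (i) is the usual $a$-contraction argument, and the new content is its converse. For small shocks the theorem takes the following form.

\begin{theorem}\label{thm:small}
Let \textup{(N)} hold at $u_L$, and consider sufficiently small $i$-shocks with left state $u_L$. If $Q_C$ is negative definite for some $C$, they satisfy the conclusion of Theorem \ref{thm:main}(i). If $Q_C$ is negative semidefinite for no $C$, they satisfy that of (ii), and also that of (iii) when \textup{(C)} holds at $u_L$ with $\sigma=\lambda_i(u_L)$.
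\end{theorem}

We apply this to the MHD system of \cite{KV,Fai}, with $\gamma>1$ and $\beta\neq0$:
\begin{equation}\label{eq:mhd}
v_t=u_x,\quad (vB)_t=\beta w_x,\quad u_t+\big(v^{-\gamma}+\tfrac12B^2\big)_x=0,\quad w_t=\beta B_x .
\end{equation}
Its entropy $\eta$ is the energy. Let $\theta=\gamma v^{-\gamma}/\beta^2$ be the squared ratio of the sound speed to the Alfv\'en speed.

\begin{theorem}\label{thm:mhd}
Fix a left state with $B\ne0$ and consider sufficiently small slow shocks of \eqref{eq:mhd}.
\begin{enumerate}
\item[(a)] If $\gamma(1-\theta)\ne(2\gamma-6)B^2/\beta^2$, they are not unique in $\mathcal S^\epsilon$ for any $\epsilon>0$.
\item[(b)] If $\gamma<5/2$ and $\sqrt\theta\le\min\{\frac{\gamma-1}{\gamma+1},\frac{5-2\gamma}3\}$, the conclusion of Theorem \ref{thm:main}(iii) holds. Thus they are not unique in $\mathcal S^\epsilon_{weak}$.
\item[(c)] Let $\eta_\mu=\eta-\mu v(u+wB/\beta)$, with $\mu>0$ fixed, and let $\eta_{\pm\mu}$ be uniformly convex on $\mathcal V$. For small $\epsilon$, these shocks are unique and $L^2$ stable up to a shift among solutions in $\mathcal S^\epsilon$ satisfying the entropy inequalities for both $\eta_\mu$ and $\eta_{-\mu}$.
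\end{enumerate}
\end{theorem}

For $\gamma=5/3$, part (b) asks that the sound speed be at most a quarter of the Alfv\'en speed. We do not settle the semidefinite borderline case, nor uniqueness in $\mathcal S^\epsilon_{weak}$ when (C) fails. We do not claim that our solutions are vanishing viscosity limits.

The mechanism is as follows. When no weight exists, some perturbation has $J_-<0<J_+$: an oscillating shock then emits relative entropy on both sides. We use this supply to fill two thin wedges with fine oscillations. These in turn produce the incoming waves that keep the shock oscillating.

The oscillations are built by convex integration \cite{Gro,MS,DS}, starting from a subsolution in a fan, as Chiodaroli, De Lellis and Kreml did in two dimensions \cite{CDK}. In one dimension, Chen, Vasseur and Yu \cite{CVY} constructed non-unique continuous solutions of $2\times2$ systems without an entropy condition. From them we take the use of $f''(r_k,r_k)$ to absorb flux errors. Correcting the entropy balance by cubic terms is an idea from the incompressible Euler equations; see \cite{DK}. For $2\times2$ systems, Krupa \cite{Kr} recently resolved the strong trace conjecture for a single entropy by convex integration; see also \cite{Tal,CFK} for results in the rigid direction. Part (c) of Theorem \ref{thm:mhd} follows the two-entropy idea of \cite{SV2}.

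\section{Preliminaries}
A \emph{state} is a quadruple $P=(U,F,H,G)$ with $F-f(U)\in\cR$. This is a linear condition on $(U,F)$. A field of states is \emph{conservative} if $U_t+F_x=0$ and $H_t+G_x=0$. Set
\[
\Err(P)=\big(R,\ H-\eta(U),\ G-q(U)-\eta'(U)R\big)\in\mathcal E,\qquad R=F-f(U),
\]
and $\cK=\{\Err=0\}$. An entropy solution is a field with values in $\cK$ such that $U_t+F_x=0$ and $H_t+G_x\le0$. We write elements of $\mathcal E$ as $Y=(Y^f,Y^\eta,Y^q)$.

Let $P'=P+\tilde P$. With the usual relative quantities $f(U'|U)$ and $q(U';U)=q(U')-q(U)-\eta'(U)(f(U')-f(U))$, direct substitution gives
\begin{multline}\label{eq:exact}
\Err(P')=\Err(P)+\Lin\tilde P\\
-\big(f(U'|U),\ \eta(U'|U),\ q(U';U)+(\eta'(U')-\eta'(U))R'\big),
\end{multline}
where $\Lin\tilde P=(\tilde F-A\tilde U,\tilde H-\eta'\tilde U,\tilde G-\eta'\tilde F)$ is evaluated at $U$. The quadratic part of the three relative quantities is $\mathcal Q(\tilde U)$, where
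\[
\mathcal Q(w)=\tfrac12\big(f''(w,w),\eta''(w,w),\eta''(Aw,w)\big),\qquad \mathcal Q(r_k)=\tfrac12\cL\one_k .
\]
A \emph{wave} of frequency $(\omega,k)\ne0$ is a vector $\tilde P$ with $\tilde F-A\tilde U\in\cR$ and $\omega(\tilde U,\tilde H)+k(\tilde F,\tilde G)=0$. Let $\Pi_c$ be the space of waves of speed $c$, that is, of frequency $(-c,1)$.

\begin{lemma}\label{lem:lin}
Let $Y\in\mathcal E$.
\begin{enumerate}
\item[(i)] If $c$ is not an eigenvalue, then $Y\in\Lin\Pi_c$ if and only if $Y^q=cY^\eta$.
\item[(ii)] If $c$ is near $\lambda_j$, $Y^q=cY^\eta$ and $l_jY^f=(c-\lambda_j)\alpha$, then $Y=\Lin\tilde P$ for the wave $\tilde P\in\Pi_c$ with $\tilde H=\eta'\tilde U+Y^\eta$ and
\[
\tilde U=\alpha r_j+\sum_{k\ne j}\frac{l_kY^f}{c-\lambda_k}r_k .
\]
\item[(iii)] For any frequency, $Y=\Lin\tilde P+\cL y$ for some $y$ and some wave $\tilde P$ of that frequency.
\end{enumerate}
\end{lemma}
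\begin{proof}
On $\Pi_c$ we have $\Lin\tilde P=((c-A)\tilde U,g,cg)$, where $g=\tilde H-\eta'\tilde U$ is arbitrary. This gives (i) and (ii). For (iii), choose $y$ so that $Y-\cL y$ satisfies the conditions in (i), or those in (ii) with $c=\lambda_j$. This is possible because $\lambda-c\one\ne0$, and because $m_j$ and $\lambda-\lambda_j\one$ are independent. If $k=0$, the only condition to meet is $(Y-\cL y)^\eta=0$.
\end{proof}

Conservative fields are produced by potentials. We take $(H,G)=(\chi_x,-\chi_t)$. When $\cR=\R^n$ we take $(U,F)=(\Xi_x,-\Xi_t)$ and set $p=1$. For wave systems we take $U=(\Xi_{xx},\Xi_{xt})$, $F=-(\Xi_{xt},\Xi_{tt})$ and set $p=2$. We abbreviate this as $P=\D\Xi$, including $\chi$ in $\Xi$. In formulas involving $p$, the component $\chi$ is always treated with $p=1$. Each wave of frequency $(\omega,k)$ equals $\D(\omega,k)\xi$ for a unique amplitude $\xi$, and we write $\D(c)=\D(-c,1)$. If two potentials for $(U,F)$ agree to order $p-1$ on a curve, the glued field satisfies $U_t+F_x=0$ across it. All of this is preserved by a Galilean change of frame.

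\begin{lemma}\label{lem:loc}
Let $c(t,x)$ be smooth. Let $\tilde P(t,x,\theta)\in\Pi_{c(t,x)}$ be smooth, compactly supported in $(t,x)$, and periodic with zero mean in $\theta$. There are a smooth phase $\varphi$ and potentials $\Xi_N$, supported in the $(t,x)$-support of $\tilde P$, such that $\D\Xi_N=\tilde P(t,x,N\varphi)+O(1/N)$.
\end{lemma}
\begin{proof}
Make $c$ constant far from the support, and solve $\varphi_t+c\varphi_x=0$ with $\varphi(0,x)=x$. Then $\varphi_x>0$. Write $\tilde P=\D(c)\xi$ and take $\Xi_N=(N\varphi_x)^{-p}(\partial_\theta^{-p}\xi)(t,x,N\varphi)$.
\end{proof}

\section{Computing the effect of one oscillation}
We describe errors in the form
\[
\Err(P)=\cL(U)e+\tau .
\]
Here $e_k$ is the energy of the oscillations of family $k$ that are still to be added. If $\rho$ is their amplitude, then $e$ has size $\rho^2$, and the remainder $\tau$ will have size at most $\rho^3$.

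\begin{lemma}\label{lem:step}
Let $e=O(\rho^2)$ and $\tau=O(\rho^3)$, with $\rho$ small. Let $\theta$ range over a probability space with mean $\langle\cdot\rangle$. Suppose that $c=\lambda_j+O(\rho)$, $\alpha(\theta)=O(\rho)$ and $y(\theta)=O(\rho^2)$ satisfy
\[
\langle\alpha\rangle=\langle\alpha^3\rangle=0,\qquad\langle y\rangle=0,\qquad y\in B_j,\qquad m_j\cdot y=(c-\lambda_j)\alpha .
\]
Then there is $\tilde P(\theta)\in\Pi_c$, of mean zero and size $O(\rho)$, such that $P'=P+\tilde P$ has $\Err(P')=\cL(U')e'+\tau'$ with
\begin{equation}\label{eq:step}
e'=e+y-\tfrac12\alpha^2\one_j+O(\rho^3),\qquad\tau'=\tau+\cN_j\langle\alpha y\rangle+O(\rho^4).
\end{equation}
The construction is smooth in the data. It gives $\tilde P=0$ and $e'=e$ if $\alpha$ and $y$ vanish identically.
\end{lemma}
\begin{proof}
We take $\tilde P$ from Lemma \ref{lem:lin}(ii) with $Y=\cL y+Y_3$. We set $\hat e=e+y-\frac12\alpha^2\one_j$ and $e'=\hat e+y_3$. The terms $Y_3,y_3=O(\rho^3)$ are chosen below. Then
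\[
\tilde U=\alpha r_j+w+O(\rho^3),\qquad w=\sum_{k\ne j}\frac{m_k\cdot y}{\lambda_j-\lambda_k}r_k .
\]
Since $\eta''(r_j,w)=0$, we have
\[
\mathcal Q(\tilde U)=\tfrac12\alpha^2\cL\one_j+\alpha(f''(r_j,w),0,0)+O(\rho^4).
\]
By \eqref{eq:exact}, $R'=M\hat e+O(\rho^3)$. Hence $(\eta'(U')-\eta'(U))R'=\alpha\,m_j\cdot\hat e+O(\rho^4)$. Also
\[
\cL(U')e'=\cL\hat e+\cL y_3+\alpha(r_j\cdot\nabla\cL)\hat e+O(\rho^4).
\]
Inserting these three expansions in \eqref{eq:exact} gives
\[
\tau'=\tau+Y_3-\cL y_3+\Gamma+O(\rho^4),\qquad \Gamma=\alpha\,\cN_jy+\alpha k_1+\alpha^3k_2,
\]
where $k_1=O(\rho^2)$ and $k_2=O(1)$ do not depend on $\theta$. Thus $\langle\Gamma\rangle=\cN_j\langle\alpha y\rangle$. Setting $Y_3=\cL y_3-\Gamma^\circ$, with $\Gamma^\circ=\Gamma-\langle\Gamma\rangle$, we obtain \eqref{eq:step}.

The two conditions of Lemma \ref{lem:lin}(ii) now read
\[
m_j\cdot y_3=l_j\Gamma^{\circ f},\qquad(\lambda-c\one)\cdot y_3=(c-\lambda_j)\,\one\cdot y+\Gamma^{\circ q}-c\Gamma^{\circ\eta}.
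\]
The right sides have mean zero and size $O(\rho^3)$, and the two linear forms are independent. We take the solution $y_3$ of least norm. Then $Y$ and $\tilde P$ have mean zero.
\end{proof}

We use the lemma with two kinds of data:
\begin{align*}
\text{(I)}\quad&\alpha=\alpha_0\cos\theta,& y&=\alpha b,\quad b\in B_j,& c&=\lambda_j+m_j\cdot b;\\
\text{(II)}\quad&\alpha=\alpha_0\cos\theta,& y&=-\tfrac14\alpha_0^2\cos(2\theta)\,d,\quad d\in Z_j,& c&=\lambda_j .
\end{align*}
Up to the errors in \eqref{eq:step}, type (I) adds $\frac12\alpha_0^2\cN_jb$ to $\tau$ and changes $e$ by $O(\alpha_0^2+\alpha_0|b|)$. Type (II) leaves $\tau$ unchanged and adds $\frac12\alpha_0^2\,\delta_{j,d}(\theta)$ to $e$, where
\begin{equation}\label{eq:delta}
\delta_{j,d}(\theta)=-\tfrac12\one_j-\tfrac12\cos(2\theta)\,(\one_j+d).
\end{equation}

\section{From subsolutions to solutions}
\begin{prop}\label{prop:ci}
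Let \textup{(N)} hold at $\bar u$, and let $e^*$ have positive entries. There are $\kappa,\rho_0,C>0$ with the following property. Let $P,e,\rho$ be smooth on an open set $\Omega\subset\R^2$, with $0<\rho<\rho_0$, $|U-\bar u|<\rho_0$ and
\begin{equation}\label{eq:sub}
|e-\rho^2e^*|<\kappa\rho^2,\qquad|\Err(P)-\cL(U)e|<\kappa^3\rho^3 .
\end{equation}
Then there is $P^\infty:\Omega\to\cK$ with $|P^\infty-P|\le C\rho$, such that $P^\infty-P$, extended by zero, is conservative on $\R^2$. If $e^*$ satisfies \eqref{eq:cone} at $\bar u$, then $P^\infty$ can be taken continuous.
\end{prop}

\begin{proof}
\emph{Step 1: removing $\tau$.} Let $|\tau|<\kappa^3\rho^3$ and $\alpha_0=\kappa\rho$. By (N) we can write, smoothly in $(U,\tau,\rho)$,
\[
\tau=\cL y^0-\tfrac12\alpha_0^2\sum_j\cN_jb_j,\qquad b_j\in B_j,\quad|b_j|\le C\kappa\rho,\quad |y^0|\le C\rho^3 .
\]
Add $y^0$ to $e$, and apply one oscillation of type (I) for each $j$. Between these oscillations $U$ moves by $O(\rho)$. We project $b_j$ on the current $B_j$, which affects $\tau$ only by $O(\rho^4)$. At the end $\tau=O(\rho^4)$, and $e$ has changed by at most $C\kappa^2\rho^2+O(\rho^3)$, with $C$ independent of $\kappa$.

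\emph{Step 2: continuous solutions.} Assume \eqref{eq:cone}. By compactness, its conclusion holds for all unit vectors with $\nu\cdot e^*\ge-3b_0$, for some $b_0>0$. Put $z=e/\rho^2-e^*$. We show that from $|z|\le b_0$ and $|\tau|<\kappa^3\rho^3$ one can reach the same bounds with $\rho^2$ replaced by $(1-\vartheta)\rho^2$, for a fixed $\vartheta>0$.

Consider the compact set
\[
S=\{\tfrac34b_0\le|z|\le b_0,\ z\cdot e^*\ge-2b_0^2\}.
\]
Each $z\in S$ has an index $j$ with $z_j>0$ and a vector $d\in Z_j(\bar u)$ with $z\cdot d=-z_j$. By \eqref{eq:delta}, $z\cdot\delta_{j,d}(\theta)=-z_j/2$ for all $\theta$. So there are finitely many pairs $(j_r,d_r)$ and smooth cutoffs $\chi_r(z)$ such that any vector
\[
\Delta=\sum_r\chi_r(z)^2\delta_r,\qquad \delta_r\in\operatorname{conv}\{\delta_{j_r,d_r}(\theta)\}_\theta,
\]
satisfies $z\cdot\Delta\le0$ everywhere and $z\cdot\Delta\le-c_1<0$ on $S$. Let $\vartheta=c_2\mu$, where $c_2(b_0|e^*|+2b_0^2)=c_1$. For $z\in S$, and also for $|z|\le b_0$ with $z\cdot e^*<-2b_0^2$, we get
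\[
|z+\mu\Delta+\vartheta e^*|^2\le b_0^2-4\vartheta b_0^2+C\mu^2 .
\]
The remaining points have $|z|\le\frac34b_0$. Hence we may fix $\mu$ so small that
\begin{equation}\label{eq:push}
|z+\mu\Delta+\vartheta e^*|\le(1-\tfrac32\vartheta)b_0\qquad\text{whenever }|z|\le b_0 .
\end{equation}

One stage of the iteration consists of Step 1, followed by one oscillation of type (II) for each $r$, with $\frac12\alpha_0^2=\mu\rho^2\chi_r(z)^2$. Here $z$ is evaluated at the start of the stage, and $d_r$ is projected on the current $Z_{j_r}$.

To realize an oscillation on $\Omega$, take a locally finite family $\zeta_m\in C_c^\infty(\Omega)$ with $\sum\zeta_m^2=1$, in which indices of equal parity have disjoint supports. Suitable functions of a proper smooth exhaustion of $\Omega$ provide one. Replace $\alpha_0$ by $\zeta_m\alpha_0$, and apply Lemmas \ref{lem:step} and \ref{lem:loc}, first for even $m$ and then for odd $m$. On each support choose $N$ so large that the error $O(1/N)$ is below $\rho^4$, and include that error in $\tau$. Every point undergoes a bounded number of oscillations in one stage.

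After the stage, $\tau=O(\rho^4)$, and $z$ has changed by $\mu\Delta$ up to an error $C\kappa^2+O(\rho_0)$. Choose $\kappa<b_0$, and then $\rho_0$, so small that this error is below $\vartheta b_0/2$ and that $|\tau|<\kappa^3(1-\vartheta)^{3/2}\rho^3$. By \eqref{eq:push} the required bounds hold.

The $k$th stage changes $P$ by at most $C(1-\vartheta)^{k/2}\rho$. So $U$ stays within $C\rho_0$ of $\bar u$, and the fields converge uniformly to a continuous $P^\infty$ with $\Err=0$. Each increment is a bounded, locally finite sum of compactly supported conservative fields. By dominated convergence, $P^\infty-P$ is conservative on $\R^2$.

\emph{Step 3: the general case.} Fix a point of $\Omega$, where $U=U_*$ and $\rho=\rho_*$, and let $\rho_k=2^{-k}\rho_*$. Let $\mathcal A_k$ be the open set of states that satisfy \eqref{eq:sub} with $\rho=\rho_k$ for some $e$, and have $|U-U_*|<C_1\rho_*(2-2^{-k})$.

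Apply Lemma \ref{lem:step} with $\cos\theta$ replaced by a variable taking the values $\pm1$. Each oscillation then splits a state into the two endpoints of a segment in a wave direction. Starting in $\mathcal A_k$, perform Step 1, with $\alpha_0^2$ in place of $\frac12\alpha_0^2$. Then split once for each $j$, with $y=0$, $c=\lambda_j$ and $\frac12\alpha^2=e_j-\rho_{k+1}^2e_j^*$. This quantity is positive for small $\kappa$. By \eqref{eq:step}, all resulting states lie in $\mathcal A_{k+1}$ if $C_1$ is large and $\rho_0$ is small.

Let $\mathcal U$ be the lamination hull of $\bigcup_k\mathcal A_k$ with respect to the directions $\bigcup_c\Pi_c$. It is open and has diameter $O(\rho_*)$. Every $P\in\mathcal U$ is the barycenter of finite order laminates in $\mathcal U$ supported arbitrarily close to $\cK$. We realize the splittings successively by Lemma \ref{lem:loc}, with constant $c$, cutoffs, and smoothed two-valued profiles. On any square this gives a compactly supported $\Xi$ such that $P+\D\Xi$ takes values in $\mathcal U$ and the mean of $|\D\Xi|^2$ is at least $\frac12\operatorname{dist}(P,\cK)^2$.

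The Baire argument of \cite{DS} now applies. Let $O$ be a small square about the chosen point, on which $P\in\mathcal A_0$ and $\rho\ge\rho_*/2$. Let $\mathcal X$ be the weak $L^2$ closure of the smooth fields $P+\D\Xi$, $\Xi\in C_c^\infty(O)$, with values in $\mathcal U$. It is compact and metrizable, and the identity from $\mathcal X$ to strong $L^2$ is of Baire class one. It therefore has a point of continuity. This field takes values in $\cK$ almost everywhere. Otherwise, applying the previous paragraph on fine grids to smooth approximations would give a sequence converging to it weakly but not strongly.

Finally, cover $\Omega$, up to a null set, by disjoint squares of this kind. On the null set, give $P^\infty$ the value in $\cK$ with first component $U$.
\end{proof}

\section{A subsolution powered by the shock}
\begin{prop}\label{prop:sub}
Suppose that some $(v_-,v_+,\varsigma)\in\mathcal T$ has $J_-<0<J_+$. Let $e^*_\pm$ have positive entries and satisfy $(\lambda-\sigma\one)\cdot e^*_\pm=0$ at $u_R$ and $u_L$ respectively. Let $\kappa>0$. For all small $\delta>0$ there are a Lipschitz curve $h$, wedges
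\[
\Omega_-=\{c_-t<x<h(t)\},\qquad\Omega_+=\{h(t)<x<c_+t\},
\]
and a field $P$ on $\{t>0\}$ with $U_t+F_x=0$ and $H_t+G_x\le0$, such that:
\begin{enumerate}
\item[(i)] On $\Omega_\pm$, $P$ is smooth and satisfies \eqref{eq:sub} with $e^*_\pm$, for some smooth $e$ and $\rho=O(\delta)$. For $t>0$, $P$ extends continuously to $\partial\Omega_\pm$, where $\rho$ tends to zero.
\item[(ii)] Outside the wedges, $P$ takes values in $\cK$. It consists of centered Lax waves of the families $k<i$ issuing from $u_L$, and of the families $k>i$ ending at $u_R$. It is continuous across $x=c_\pm t$.
\item[(iii)] $U$ is within $O(\delta)$ of $u_L$ to the left of $h$, and of $u_R$ to its right. Its traces on $h$ form a Lax shock, and for some $\Lambda>0$ they equal
\[
u_{L}+\delta v_-\cos(\Lambda\log t)+O(\delta^2),\qquad u_{R}+\delta v_+\cos(\Lambda\log t)+O(\delta^2).
\]
\end{enumerate}
\end{prop}

\begin{proof}
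Pass to the frame in which $\sigma=0$, and write $\bar u_-=u_L$, $\bar u_+=u_R$. Brackets denote jumps. We drop $\pm$ when both sides are treated alike. Coefficients are evaluated at $\bar u$ unless stated otherwise.

\emph{Step 1: a periodic pattern.} In auxiliary variables $(T,X)$, set
\[
w=\sum_k(l_kv)\,r_k\cos(T-X/\lambda_k),\qquad P^{(1)}=(w,Aw,\eta'w,\eta'Aw).
\]
Then $\Lin P^{(1)}=0$, and $P^{(1)}=\D\Xi^{(1)}$ for a potential that is a first harmonic in $T$.

The function $\mathcal Q(w)$ is a finite sum of non-constant plane waves, $2\pi$-periodic in $T$, plus a constant in the range of $\cL$. By Lemma \ref{lem:lin}(iii) there are trigonometric polynomials $\Xi^{(2)}$ and $y$ with
\begin{equation}\label{eq:second}
\Lin\D\Xi^{(2)}=\mathcal Q(w)+\cL y .
\end{equation}
On $X=0$, the last component of the left side has zero mean in $T$, while that of $\mathcal Q(w)$ is $J\cos^2T$. So $\lambda\cdot y(T,0)$ has mean $-J/2$. We can make it constant. Choose $c\ne0$ that is not an eigenvalue, and $d$ with $(\lambda-c\one)\cdot d=0$ and $\lambda\cdot d=1$. By Lemma \ref{lem:lin}(i), we may add $g(T-X/c)\,d$ to $y$ for any trigonometric polynomial $g$ of mean zero. We may thus assume
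\begin{equation}\label{eq:yflux}
\lambda\cdot y(T,0)=-J/2 .
\end{equation}

Next we match the two sides on the curve $X=\delta\varsigma\sin T$. Only the potentials of $(U,F)$ are concerned. Let $\D(0)\xi_0=([\bar u],0)$, and consider on this curve
\begin{equation}\label{eq:jets}
\partial_X^l\Big(\xi_0\frac{X^p}{p!}+\delta[\Xi^{(1)}]+\delta^2[\Xi^{(2)}]\Big),\qquad 0\le l<p .
\end{equation}
The terms of order $\delta$ are first harmonics in $T$. Their $T$-derivatives of order $p-l$ are linear functions of the first order jump of the normal flux. That jump is $([Av]-\varsigma[\bar u])\cos T=0$, so these terms vanish.

The terms of order $\delta^2$ are trigonometric polynomials in $T$. We cancel them by adding to $\Xi_+^{(2)}$ the solution of $\Lin\D\Xi=0$ with the opposite Cauchy data on the non-characteristic line $X=0$. This solution is a trigonometric polynomial plus a polynomial in $X$ of degree less than $p$. It does not affect \eqref{eq:second} or \eqref{eq:yflux}. Now \eqref{eq:jets} is $O(\delta^3)$, together with its $T$-derivatives.

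Take a cutoff $\zeta\in C_c^\infty(-1,1)$ equal to $1$ near $0$, and define
\[
\Xi^{osc}=\delta\,\zeta(\delta^2X)\,\Xi^{(1)}+\delta^2\zeta(\delta^2X)^2\,\Xi^{(2)} .
\]

\emph{Step 2: the mean states.} Let $K$ be large and $\rho=\sqrt K\delta$. Put $\bar e=K\delta^2e^*+\delta^2e^\sharp$, where $e^\sharp$ is fixed with $\lambda\cdot e^\sharp=J/4$. Since $A$ is invertible, there is a state $\bar P$ with
\[
\bar F=f(\bar u),\qquad\Err(\bar P)=\cL(\bar U)\bar e,\qquad\bar U=\bar u+O(K\delta^2).
\]
Let $P=\bar P+\D\Xi^{osc}$ and $e=\bar e+\delta^2\zeta(\delta^2X)^2y$. By \eqref{eq:exact} and \eqref{eq:second}, for $K\delta\le1$,
\begin{equation}\label{eq:margin}
|e-\rho^2e^*|\le C\delta^2=CK^{-1}\rho^2,\qquad|\tau|\le CK\delta^3=CK^{-1/2}\rho^3,
\end{equation}
with $C$ independent of $K$. Fix $K$ so that \eqref{eq:sub} holds with a factor $\frac12$ to spare, even when this $C$ is increased by the bounded amounts arising in Step 3. From now on constants may depend on $K$. By \eqref{eq:yflux},
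\begin{equation}\label{eq:signs}
\lambda\cdot e=-\tfrac14\delta^2J+O(\delta^3)\ \text{ on the curve},\qquad\lambda\cdot e=\tfrac14\delta^2J\ \text{ at }|X|=\delta^{-2}.
\end{equation}

\emph{Step 3: placing the pattern in a wedge.} Let $\Lambda$ be large, depending on $\delta$. For a speed $\sigma'=O(1/\Lambda)$ to be determined, set
\begin{gather*}
T=\Lambda\log t,\qquad X=\frac{\Lambda(x-\sigma't)}t,\\
h(t)=\sigma't+\frac t\Lambda\,\delta\varsigma\sin T,\qquad c_\pm=\sigma'\pm\frac1{\Lambda\delta^2}.
\end{gather*}
Let $u'_-$ be reached from $u_L$ by Lax waves of the families $k<i$. Let $u_R$ be reached from $u'_+$ by Lax waves of the families $k>i$ \cite{Lax}. Write $(\bar U_\pm-\bar u_\pm,0)=\D(0)\xi_\pm$, and replace the first two components of $\bar P_\pm$ by
\[
(\bar U'_\pm,\bar F'_\pm)=(u'_\pm,f(u'_\pm))+\D(c_\pm)\xi_\pm .
\]
The Rankine--Hugoniot relation then holds across $x=c_\pm t$. We also require $[\bar F']=\sigma'[\bar U']$. This equation is an $O(1/\Lambda)$ perturbation, in $C^1$, of $[f(u')]=\sigma'[u']$. By \eqref{eq:majda} and the implicit function theorem it determines $\sigma'$ and the $n-1$ wave strengths, all of size $O(1/\Lambda)$.

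On $\Omega_\pm$ take
\[
P=\bar P'_\pm+\D\big((t/\Lambda)^p\,\Xi^{osc}_\pm(T,X)\big).
\]
This differs from the field of Step 2 by $O(1/\Lambda)$. We choose $\Lambda$ so that all such errors are below $\delta^3$.

We have $[(\bar U',\bar F')]=\D(\sigma')\xi'$ with $\xi'=\xi_0+O(K\delta^2)$. The two full potentials therefore differ by $(t/\Lambda)^p(\xi'X^p/p!+[\Xi^{osc}])$. By Step 1, the $X$-derivatives $g_l(T)$ of the last factor on the curve, for $l<p$, are $O(K\delta^3)$, together with their $T$-derivatives. Subtract
\[
(t/\Lambda)^p\,\zeta(X)\sum_{l<p}g_l(T)(X-\delta\varsigma\sin T)^l
\]
from the potential on $\Omega_+$. Now $U_t+F_x=0$ holds across $h$, and \eqref{eq:margin} and \eqref{eq:signs} persist. The field is invariant under dilation by $e^{2\pi/\Lambda}$. Hence the bounds in the next step are uniform in $t$.

\emph{Step 4: boundary layers.} It remains to bring $P$ to $\cK$ at the four lateral boundaries of the wedges. Since $J_-<0<J_+$, \eqref{eq:signs} shows that $\lambda\cdot e\le-c\delta^2$ on the two arcs having their wedge on the right, and $\lambda\cdot e\ge c\delta^2$ on the other two. By symmetry we treat an arc $x=g(t)$ of the first kind. Note that $\dot g=O(\delta)$.

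Let $P^1,e^1,\tau^1$ be the values on the arc. For $0\le\vartheta\le1$, the implicit function theorem gives a state $P^\vartheta(t)$ with the same normal flux $F-\dot gU$ and with
\[
\Err(P^\vartheta)=\vartheta\cL(U^\vartheta)e^1+\vartheta^2\tau^1 .
\]
Then $P^0\in\cK$ and $P^\vartheta-P^1=O(\delta^2)$. Let $j^\vartheta=G^\vartheta-\dot gH^\vartheta$. We differentiate in $\vartheta$, using $q'=\eta'A$ and the constancy of the normal flux:
\[
\partial_\vartheta j^\vartheta=\partial_\vartheta(\Err^q-\dot g\Err^\eta)+\eta''(\partial_\vartheta U,R)=\lambda\cdot e^1+O(\delta^3)<0 .
\]
We can write $P^\vartheta-P^1=\D(\dot g)\xi^\vartheta+(0,0,0,j^\vartheta-j^1)$.

Let $z=(x-g(t))/(\ell t)$, with $\ell$ small. Let $\vartheta(z)$ be nondecreasing, smooth for $z>0$, equal to $\sqrt z$ near $0$, and equal to $1$ for $z\ge1$. Let $I$ denote integration in $z$ from $0$. Add to $P$ the field
\[
\D\big((\ell t)^p\,\zeta(\sqrt\ell\,z)\,I^p\xi^{\vartheta(z)}\big)+\big(0,0,0,j^{\vartheta(z)}-j^1\big).
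\]
The potential vanishes to order $p-1$ on the arc, so $U_t+F_x=0$ is preserved. In the wedge, $H_t+G_x=\partial_xj^{\vartheta(z)}\le0$.

For $z\le1$ the new field is $P^{\vartheta(z)}+O(\ell z)$. For $z\ge1$ it is $P+O(\sqrt\ell)$. Here the constants may depend on $\delta$ and $\Lambda$. Replace $e$ by $\vartheta e$ and $\rho$ by $\sqrt\vartheta\rho$. For $z\le1$ the new remainder is $\vartheta^2\tau^1+O(\ell z)$, and $z\le C\vartheta^{3/2}$. So \eqref{eq:sub} holds when $\ell$ is small.

On the outer rays, $P^0$ is the state of $\cK$ over $u'_\pm$, by uniqueness in the implicit function theorem. On $h$, the two states $P^0$ satisfy the Rankine--Hugoniot relation and have the expansions in (iii). By continuity they form a Lax shock that dissipates entropy. Hence $H_t+G_x\le0$ on $\{t>0\}$.
\end{proof}

\section{Proof of main theorems}
\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) For a.e. $t$, the triple $(u_-,u_+,\dot h)$ satisfies the Rankine--Hugoniot relation \cite[Lemma 6]{LV}. The entropy inequality gives
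\[
\frac{dE}{dt}\le\big(q(u_+;u_R)-\dot h\,\eta(u_+|u_R)\big)-a\big(q(u_-;u_L)-\dot h\,\eta(u_-|u_L)\big).
\]
Near $(u_L,u_R,\sigma)$ such triples form a manifold with tangent space $\mathcal T$. On it, the right side equals $J_+-aJ_-$ up to cubic terms, so it is nonpositive for small $\epsilon$. Since $E(0)=0$, we get $E\equiv0$. Thus $u$ is the shock placed on $h$, and $\dot h=\sigma$.

(ii) and (iii). The joint range of two real quadratic forms is a convex cone \cite{Din}. Suppose that the range of $(J_-,J_+)$ misses the open quadrant $\{J_-<0<J_+\}$. Separation gives $a_\pm\ge0$, not both zero, with $a_+J_+\le a_-J_-$ on $\mathcal T$. Since $1<i<n$, each of $J_\pm$ is indefinite on $\mathcal T$, so both $a_\pm$ are positive. This contradicts the hypothesis. Hence some element of $\mathcal T$ has $J_-<0<J_+$.

At both end states there are eigenvalues on both sides of $\sigma$. So there are positive vectors $e_\pm^*$ with $(\lambda-\sigma\one)\cdot e^*_\pm=0$. In case (iii) take those given by (C). Apply Proposition \ref{prop:sub}, with $\kappa$ from Proposition \ref{prop:ci} and $\delta$ small. Then apply Proposition \ref{prop:ci} in $\Omega_-$ and in $\Omega_+$.

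The resulting field takes values in $\cK$, so its first component $u$ solves \eqref{eq:cl}. It is bounded and equals the Riemann data outside a cone, so it attains those data in $L^1$. Since $|u-U|\le C\rho$ and $\rho$ vanishes on the lateral boundaries, $u$ has the same traces there as $U$. These are within $O(\delta)$ of $(u_L,u_R)$ on $h$. They oscillate with amplitude comparable to $\delta$, so letting $\delta\to0$ gives infinitely many solutions.

In case (iii), $u$ is continuous except on $h$ and on the shocks among the $n-1$ outgoing waves, where it has one-sided limits. In particular $u(t,\cdot)$ has one-sided limits everywhere, for each $t>0$. Dominated convergence gives strong traces on every Lipschitz curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We recover the expansion of \cite{Fai} in our notation. Write $u_R=u_L-sr_i+O(s^2)$ with $s>0$, so that
\[
\lambda_i(u_{L})-\sigma=\tfrac12m_{ii}s+O(s^2),\qquad\lambda_i(u_R)-\sigma=-\tfrac12m_{ii}s+O(s^2).
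\]
Split $v_\pm=v_\pm^\perp+\alpha_\pm r_i(\bar u_\pm)$ in the respective eigenbases, and put $v=v_-^\perp\in V$. Then $(v,\alpha_-,\alpha_+)$ are coordinates on $\mathcal T$. Normalize them to have length one. The relation defining $\mathcal T$ gives $\varsigma=O(1)$ and
\[
(A_+-\sigma)v_+^\perp=(A_--\sigma)v+O(s)\,r_i+O(s^2).
\]
Thus $v_+^\perp=v+sy+O(s^2)$, with $(A-\lambda_i)y=f''(r_i,v)$ modulo $r_i$. It follows that
\begin{multline*}
\eta_+''\big(v_+^\perp,(A_+-\sigma)v_+^\perp\big)-\eta''\big(v,(A_--\sigma)v\big)\\
=s\big(\eta''(v,f''(r_i,v))-\eta'''(r_i,v,(A-\lambda_i)v)\big)+O(s^2).
\end{multline*}
Differentiating $q'=\eta'A$ twice and using the symmetry of $q'''$ shows that the coefficient of $s$ is $l_if''(v,v)$. Therefore
\begin{multline*}
2(J_+-aJ_-)=s\big(l_if''(v,v)-\tfrac12m_{ii}(\alpha_-^2+\alpha_+^2)+O(s)\big)\\
-(a-1)\big(\eta''((A-\lambda_i)v,v)+O(s)\big).
\end{multline*}
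If $Q_C$ is negative definite, so is this form for $a=1+Cs$ and small $s$.

Conversely, suppose that the form is negative semidefinite for some $a=a(s)$, along a sequence $s\to0$. The form $\eta''((A-\lambda_i)v,v)$ is indefinite on $V$, so $(a-1)/s$ is bounded. Any limit $C$ makes $Q_C$ negative semidefinite. As (N) and (C) are open conditions, Theorem \ref{thm:main} applies.
\end{proof}

\section{Systems satisfying the hypotheses}\label{sec:ex}
Let $\cR=\R^n$, and fix $\eta$ and a state $\bar u$. Adding $\nabla\Phi(\eta'(u)-\eta'(\bar u))$ to $f$ keeps $\eta$ an entropy, for any smooth $\Phi$. A homogeneous cubic $\Phi$ changes $l_jf''(r_k,r_m)$ at $\bar u$ by an arbitrary symmetric tensor, and leaves $A(\bar u)$ unchanged. In particular the numbers $m_{jk}$ can be prescribed freely, and $M$ is generically invertible.

When $M$ is invertible, the vectors $(R,0,0)$ span the two-dimensional quotient of $\mathcal E$ by the range of $\cL$. Now $\one_j\in B_j$, and $\cN_j\one_j$ equals $-(f'''(r_j,r_j,r_j),0,0)$ plus terms depending only on $f'$, $f''$ and $\eta$. A homogeneous quartic $\Phi$ changes the vectors $f'''(r_j,r_j,r_j)$ arbitrarily and independently. Hence (N) holds for an open and dense set of third order jets of $f$ at $\bar u$.

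For (C), let $n\ge3$. Fix generic off-diagonal entries $m_{jk}$, and set $m_{jj}=0$ for the moment. Then $m_j$ and $\lambda-\lambda_j\one$ are still independent, and $\one_j\in Z_j$. So $\nu_j>0$ implies $\nu\not\perp Z_j$, and \eqref{eq:cone} holds for every positive $e^*$. By compactness it persists, for a given $e^*$, when the $m_{jj}$ are small and positive.

This construction leaves the form $l_if''$ on $V$ free to range over an open dense set. Thus, for every $n\ge3$, both alternatives of Theorem \ref{thm:small} occur on open sets of systems satisfying (N) and (C). For those systems, Faile's condition is the threshold for uniqueness in $\mathcal S^\epsilon_{weak}$ itself.

\section{Application to MHD}
Put $b=vB/\beta$, $\mathbf v=(v,b)$ and $\mathbf u=(u,w)$. Then \eqref{eq:mhd} is the wave system with
\[
W=\frac{v^{1-\gamma}}{\gamma-1}+\frac{\beta^2b^2}{2v},\qquad\eta=\tfrac12|\mathbf u|^2+W .
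\]
For $b\ne0$, $W''$ has eigenvalues $c_s^2<c_f^2$, with orthonormal eigenvectors $\mathbf e_s,\mathbf e_f$. We label the four families $s\pm$ and $f\pm$, with speeds $\pm c_s$ and $\pm c_f$. For a family $k$ of mode $m\in\{s,f\}$,
\[
r_k=\frac{(\mathbf e_m,-\lambda_k\mathbf e_m)}{\sqrt2\,c_m},\qquad f''(r_k,r_k)=(0,-\nabla\log c_m).
\]
Let $m'$ denote the other mode. For $j$ of mode $m$, it follows that $m_j=m_{jj}\Sigma_m$, where $\Sigma_m$ has entries $1$ on mode $m$ and entries
\[
\varrho_m=\frac{\mathbf e_m\cdot\nabla\log c_{m'}}{\mathbf e_m\cdot\nabla\log c_m}
\]
on mode $m'$.

To compute these ratios, use
\begin{equation}\label{eq:trdet}
c_s^2c_f^2=\gamma\beta^2v^{-\gamma-2},\qquad c_s^2+c_f^2=\gamma v^{-\gamma-1}+\frac{\beta^2}v+\frac{\beta^2b^2}{v^3}.
\end{equation}
The numbers $x_m=c_m^2v/\beta^2$ satisfy $x_sx_f=\theta$ and $(1-x_s)(x_f-1)=b^2/v^2$. In particular $x_s<1<x_f$. The vector $\mathbf e_m$ is parallel to $(v,b/(1-x_m))$. Write $x=x_m$ and $x'=x_{m'}$, and differentiate \eqref{eq:trdet} along this vector. We obtain
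\begin{align*}
(x'-x)\,\partial\log c_m^2&=3x(1-x')+(\gamma+1)x'(x-1),\\
(x'-x)\,\partial\log c_{m'}^2&=(\gamma-1)x(1-x')+x'(x-1).
\end{align*}
The factors $1-x'$ and $x-1$ have the same sign. So all fields are genuinely nonlinear, and
\begin{equation}\label{eq:rho}
\varrho_s\text{ and }\varrho_f\text{ lie between }\frac{\gamma-1}3\text{ and }\frac1{\gamma+1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:mhd}]
By reflection we may take $i=s+$.

(a) Orient $r_i$ so that $m_{ii}>0$. By \eqref{eq:rho}, $m_{ik}>0$ for all $k$. Given $C$, choose $k\ne i$ with $C(\lambda_k-\lambda_i)\le0$. Then $Q_C(r_k)>0$. So no $Q_C$ is negative semidefinite, and it remains to check (N).

By \eqref{eq:trdet}, $\nabla\log c_s$ and $\nabla\log c_f$ are independent. Define the vector field $\mathbf p$ by $\mathbf p\cdot\nabla\log c_m=1$ for both modes. Identifying $\cR$ with $\R^2$, the range of $\cL$ is the kernel of $\Theta(Y)=Y^\eta+\mathbf p\cdot Y^f$. From \eqref{eq:trdet},
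\begin{gather*}
\mathbf p=\frac1{\gamma+2}\Big(-4v,\ \frac{\gamma(1-\theta)v^2}b+(\gamma-4)b\Big),\\
(\gamma+2)(1+\operatorname{div}\mathbf p)=2\gamma-6-\gamma(1-\theta)\frac{v^2}{b^2}.
\end{gather*}
Let $j$ have mode $m$, and choose $y$ with $My=\mathbf e_m$. Transferring weight between $f+$ and $f-$ does not change $My$, so we can arrange that $y\in B_j$. In the sum defining $\cN_jy$, only the opposite family of mode $m$ contributes, and the sum equals $-\nabla\log c_m/(2\sqrt2\,c_m)$. Differentiating $\Theta\cL=0$ gives $-\Theta(r_j\cdot\nabla\cL)y=(r_j\cdot\nabla\mathbf p)\cdot My$. Therefore
\[
\sqrt2\,c_m\,\Theta(\cN_jy)=\tfrac12+\mathbf e_m\cdot(\nabla\mathbf p)\,\mathbf e_m .
\]
The sum of the right side over the two modes is $1+\operatorname{div}\mathbf p$, which is nonzero by hypothesis. So (N) holds, and Theorem \ref{thm:small} applies.

(b) Here $\theta<1$ and $\gamma<3$, so the hypothesis of (a) holds. By \eqref{eq:rho}, $0<\varrho_m<1$. Moreover $c_s/c_f=\sqrt\theta/x_f<\sqrt\theta\le1-2\varrho_f$, which means that
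\[
c_*:=\frac{c_f-c_s}{2c_f}-\varrho_f>0 .
\]
Choose a positive $e^*$ with $(\lambda-c_s\one)\cdot e^*=0$. This does not restrict $e_i^*$, which we take so large that $c_*e_i^*>e^*_{f\pm}$.

Suppose that $\nu\ne0$ is orthogonal to $Z_j$ whenever $\nu_j>0$. We must show that $\nu\cdot e^*<0$. This is clear if no entry of $\nu$ is positive. Otherwise, for each $j$ with $\nu_j>0$, of mode $m$ say,
\[
\nu=\nu_j\Sigma_m+C(\lambda-\lambda_j\one).
\]
The constant $C$ does not depend on $j$, because $\lambda$ is odd under reflection while $\Sigma_m$ and $\one$ are even. There are four cases.
\begin{itemize}
\item A slow entry $\nu_j$ and a fast entry $\nu_k$ are positive. Then $\nu_j\Sigma_s-\nu_k\Sigma_f$ is a multiple of $\one$. This gives $\nu_j(1-\varrho_s)+\nu_k(1-\varrho_f)=0$, which is impossible.
\item Both entries of one mode are positive. Since $\Sigma_m$ and $\one$ are independent, $C=0$. Then all entries are positive, and we are in the first case.
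\item Only one entry is positive, and it is slow, say $j=s+$. Then $\nu_{s-}=\nu_j-2Cc_s\le0$ forces $C>0$. Hence $\nu_{f+}=\nu_j\varrho_s+C(c_f-c_s)>0$, a contradiction. The case $j=s-$ is symmetric.
\item Only one entry is positive, and it is fast. Normalize $\nu_j=1$. The other fast entry is nonpositive, so $C\lambda_j\ge\frac12$. Both slow entries are then at most $\varrho_f-|C|(c_f-c_s)\le-c_*$. Hence $\nu\cdot e^*\le e_j^*-c_*e_i^*<0$.
\end{itemize}
Thus (C) holds, and Theorem \ref{thm:small} gives (b).

(c) Smooth solutions satisfy the classical identity
\[
(\mathbf u\cdot\mathbf v)_t=\big(\mathbf v\cdot W'-W+\tfrac12|\mathbf u|^2\big)_x .
\]
So $\eta_\mu=\eta-\mu\,\mathbf u\cdot\mathbf v$ is an entropy. Its Hessian is diagonal in the basis $r_k$, with entries $1+\mu/\lambda_k$. In \eqref{eq:E}, take $a=1$, and use $\eta_\mu$ on the left and $\eta_{-\mu}$ on the right. As in the proof of Theorem \ref{thm:main}(i), it suffices to show that the form
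\[
\sum_k\Big[(\lambda_k^+-\sigma)\Big(1-\frac\mu{\lambda_k^+}\Big)(v_+^k)^2-(\lambda_k^--\sigma)\Big(1+\frac\mu{\lambda_k^-}\Big)(v_-^k)^2\Big]
\]
is negative definite on $\mathcal T$. Here $v^k_\pm$ are the components in the two eigenbases.

Use the coordinates $(v,\alpha_-,\alpha_+)$ from the proof of Theorem \ref{thm:small}, normalized to length one. The term $k=i$ is at most $-cs(\alpha_-^2+\alpha_+^2)$. The other terms add up to
\[
-2\mu\sum_{k\ne i}\frac{\lambda_k-\lambda_i}{\lambda_k}(v_-^k)^2+O(s|v|+s^2).
\]
For a slow family, $(\lambda_k-\lambda_i)/\lambda_k>0$ for all $k\ne i$. So the form is negative definite for small $s$. The modified functional is non-increasing, and it is comparable to the squared $L^2$ distance from the shock placed on $h$. This gives stability up to a shift, and uniqueness.
\end{proof}

\begin{thebibliography}{CDK}
\bibitem[BG]{BG} A. Bressan and G. Guerra, \emph{Unique solutions to hyperbolic conservation laws with a strictly convex entropy}, arXiv:2305.10737.
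\bibitem[CKV]{CKV} G. Chen, S. G. Krupa and A. F. Vasseur, \emph{Uniqueness and weak-BV stability for $2\times2$ conservation laws}, Arch. Ration. Mech. Anal. 246 (2022).
\bibitem[CVY]{CVY} R. M. Chen, A. F. Vasseur and C. Yu, \emph{Nonuniqueness for continuous solutions to 1D hyperbolic systems}, arXiv:2407.02927.
\bibitem[CFK]{CFK} J. Cheng, C. Faile and S. G. Krupa, \emph{The unique limit of the Glimm--Lax construction for Sobolev data and obstructions to 1-d convex integration}, arXiv:2601.01349.
\bibitem[CDK]{CDK} E. Chiodaroli, C. De Lellis and O. Kreml, \emph{Global ill-posedness of the isentropic system of gas dynamics}, Comm. Pure Appl. Math. 68 (2015).
\bibitem[DK]{DK} C. De Lellis and H. Kwon, \emph{On nonuniqueness of H\"older continuous globally dissipative Euler flows}, Anal. PDE 15 (2022).
\bibitem[DS]{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
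\bibitem[Din]{Din} L. L. Dines, \emph{On the mapping of quadratic forms}, Bull. Amer. Math. Soc. 47 (1941).
\bibitem[Fai]{Fai} C. Faile, \emph{Necessary and sufficient conditions for $a$-contraction}, arXiv preprint, April 2025.
\bibitem[GKV]{GKV} W. Golding, S. G. Krupa and A. F. Vasseur, \emph{Sharp $a$-contraction estimates for small extremal shocks}, J. Hyperbolic Differ. Equ. 20 (2023).
\bibitem[Gro]{Gro} M. Gromov, \emph{Partial Differential Relations}, Springer, 1986.
\bibitem[KV]{KV} M.-J. Kang and A. F. Vasseur, \emph{Criteria on contractions for entropic discontinuities of systems of conservation laws}, Arch. Ration. Mech. Anal. 222 (2016).
\bibitem[Kr]{Kr} S. G. Krupa, \emph{The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture}, arXiv:2609.09353.
\bibitem[Lax]{Lax} P. D. Lax, \emph{Hyperbolic systems of conservation laws II}, Comm. Pure Appl. Math. 10 (1957).
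\bibitem[LV]{LV} N. Leger and A. F. Vasseur, \emph{Relative entropy and the stability of shocks and contact discontinuities for systems of conservation laws with non-BV perturbations}, Arch. Ration. Mech. Anal. 201 (2011).
\bibitem[MS]{MS} S. M\"uller and V. \v{S}ver\'ak, \emph{Convex integration for Lipschitz mappings and counterexamples to regularity}, Ann. of Math. 157 (2003).
\bibitem[SV1]{SV1} D. Serre and A. F. Vasseur, \emph{About the relative entropy method for hyperbolic systems of conservation laws}, Contemp. Math. 658 (2016).
\bibitem[SV2]{SV2} D. Serre and A. F. Vasseur, \emph{The relative entropy method for the stability of intermediate shock waves; the rich case}, Discrete Contin. Dyn. Syst. 36 (2016).
\bibitem[Tal]{Tal} L. Talamini, \emph{Strong traces for solutions of $2\times2$ nonlinear hyperbolic systems}, arXiv:2606.23497.
\end{thebibliography}
\end{document}
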